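\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator*{\LIM}{LIM}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf Infinite products of moderate growth, automorphic forms\\[2pt]
and generalized Kac-Moody algebras}
\end{center}
\begin{center}
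Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace*{1cm}

\noindent
We consider infinite products over a Lorentzian lattice whose exponents depend only on the norm and on a congruence class. We prove that such a product is an automorphic form if and only if its Fourier coefficients are supported in a light cone and grow polynomially. The exponents are then the coefficients of a modular form. No transformation law is assumed. The result holds for every lattice of rank at least $5$ and for large classes in ranks $3$ and $4$. For generalized Kac-Moody superalgebras with root multiplicities of this type it decides when the denominator function is automorphic.

\section{Introduction}

The denominator function of a generalized Kac-Moody algebra with Lorentzian root lattice is sometimes an automorphic form. The first examples are due to Borcherds \cite{B2} and to Gritsenko and Nikulin \cite{GN}. Scheithauer \cite{S1} added two families of twisted fake monster algebras and superalgebras, and pointed out that no condition for this phenomenon is known. Borcherds asks for all algebras of this kind in Problem 16.2 of \cite{B3}. Much has been learned about their classification when the denominator is assumed to be an automorphic product of singular weight \cite{S2,WW,SWW}. But Sun, Wang and Williams \cite{SWW} note that a criterion for modularity is still lacking.

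The standard examples share two properties which can be read off from the algebra. The multiplicity of a root depends only on its norm and a congruence class, and the coefficients in the sum of the denominator identity grow polynomially. Here we prove that these two properties force the denominator function to be automorphic. They also force the generating function of the root multiplicities to be a modular form of weight $1-n/2$, where $n$ is the rank. If the lattice splits a hyperbolic plane we obtain an exact converse of Borcherds' theorem: the infinite product attached to an arbitrary formal $q$-series has moderate growth only if the series is modular. The weight of the automorphic form is not restricted.

The converse theorems of Bruinier \cite{Br1,Br2} and Metzler \cite{Me} and the characterization of Heim and Murase \cite{HM} start from an automorphic form and show that it is a Borcherds product. The convergence theorems of Bruinier and Raum \cite{BR} and Pollack \cite{P} start from a series whose Fourier-Jacobi coefficients are modular. In our situation neither kind of modularity is given. The nearest analogue is the theorem of Cummins and Gannon \cite{CG} in rank $2$, which derives modularity from modular equations. Our proof reverses the argument of \cite{B2}, where the zeros of a product are found from the Rademacher expansion of its exponents. The vanishing of a Rademacher series at negative indices, which is central below, is the classical expansion of zero.

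The paper is organized as follows.

Section 2 contains the notation, the results we quote and the two main theorems.

In section 3 we show that the zeros of the product are quadrics, determine their arithmetic and deduce an exact formula for the exponents.

In section 4 we form a Poincar\'e series from the zeros. A sieve argument shows that it belongs to a congruence subgroup. Hence the exponents are modular.

In section 5 we prove that the product is automorphic.

The last section gives the consequences for generalized Kac-Moody algebras.

\section{Lattices and infinite products}

\subsection{Lattices}

Let $K$ be an even lattice of signature $(1,n-1)$. Put $L=K'$, $V=K\otimes\Q$, $Q(\lambda)=\lambda^2/2$, $\kappa=1+n/2$ and $e(x)=e^{2\pi ix}$. Throughout we assume that
\begin{itemize}
\item $n\geq4$ and $K$ contains a nonzero vector of norm $0$, or
\item $n=3$ and $K$ splits $II_{1,1}$.
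\end{itemize}
By Meyer's theorem this is no condition if $n\geq5$.

Let $C\subset V_\R$ be one of the two open cones of positive norm vectors and $\T=V_\R+iC$. Let $\Gamma_K$ be the group of isometries of $K$ which preserve $C$ and act trivially on $L/K$. For $z,v\in K$ with $z^2=(z,v)=0$ it contains the Eichler transformations
\[ \lambda\mapsto\lambda+j(\lambda,z)v-j(\lambda,v)z-j^2Q(v)(\lambda,z)z,\qquad j\in\Z . \]
Hence the orbit of a nonzero $\lambda\in V$ under a subgroup of finite index contains a parabola
\begin{equation}\label{parab}
\lambda_j=\lambda+jv_1+j^2v_2,\qquad v_1,v_2\mbox{ linearly independent}.
\end{equation}

Put $N=6|\det K|$. A positive integer is \emph{good} if it is prime to $N$. The letter $s$ denotes positive integers composed of primes dividing $N$, and $c_S$ is the largest such divisor of $c$. The subscripts $S$ and $g$ refer to the completions at the primes dividing $N$ and at the good primes, so that $\hat\Z=\Z_S\times\Z_g$. Let $\psi_p$ be the character of $\Q_p/\Z_p$ with $\psi_p(x)=e(x)$ on $\Z[1/p]$. Then $e(x)=\psi_S(x)\psi_g(x)$ for $x\in\Q$.

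Let $\Omega=\{(\gamma,m):\gamma\in L/K,\ m\in Q(\gamma)+\hat\Z\}$, and let $\Omega_0$ be the image of $L\otimes\hat\Z$ under $\lambda\mapsto(\lambda+K,Q(\lambda))$. Since $V$ is isotropic, every point of $\Omega_0$ comes from a vector all of whose $p$-adic components are nonzero. There $Q$ is a submersion. So $\Omega_0=\Omega_{0,S}\times\Z_g$ is compact and open. Every point of $\Omega_0$ with $m\in\Q\setminus\{0\}$ comes from a vector of $L$. This is clear for $n=3$ and follows from strong approximation for $n\geq4$ (\cite{Ca}, Ch.~9, Theorem 1.5).

\subsection{The singular theta correspondence}

Let $\rho_K$ be the Weil representation on $\C[L/K]$ as in \cite{B3}. We use the slash operators of weight $1-n/2$ and type $\rho_K$, and of weight $\kappa$ and type $\bar\rho_K$. Both factor through $SL_2(\Z)$, and $-1$ acts by $e^\gamma\mapsto e^{-\gamma}$. For $M=\left(\begin{smallmatrix}u&b\\c&d\end{smallmatrix}\right)$ with $c>0$, lifted with the principal square root, Shintani's formula (\cite{Sh}, Proposition 1.6) reads
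\begin{equation}\label{shin}
\sum_{v\in(\beta+K)/cK}e\Big(\frac{uQ(v)-(\lambda,v)+dQ(\lambda)}{c}\Big)=\vartheta\,c^{n/2}\rho_K(M)_{\beta,\lambda+K}
\end{equation}
with an algebraic constant $\vartheta\neq0$.

By an automorphic form we mean a function on $\T$ which transforms, with rational weight and a multiplier of finite order, under an arithmetic subgroup of the orthogonal group of $V\oplus(II_{1,1}\otimes\Q)$. Fix $Y_0\in C$ with $Y_0^2=1$ which is orthogonal to no nonzero vector of $L$, and put $L^+=\{\lambda\in L:(\lambda,Y_0)>0\}$.

We use Theorem 13.3 of \cite{B3} in the following form. Let $z$ be a primitive norm $0$ vector of $II_{1,1}(N')$. Let $F$ be a weakly holomorphic modular form of weight $1-n/2$ for the Weil representation of $K\oplus II_{1,1}(N')$ with integral coefficients $c_\delta(m)$. Then
\begin{equation}\label{borch}
e((\rho,Z))\prod_{\lambda\in L^+}\prod_{j\bmod N'}\big(1-e((\lambda,Z)+j/N')\big)^{c_{\lambda+jz/N'}(Q(\lambda))}
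\end{equation}
is a meromorphic automorphic form for some $\rho\in V$. Its zeros and poles are the rational quadratic divisors $\lambda^\perp$, with order $\sum_{x>0}c_{x\lambda}(x^2Q(\lambda))$.

\subsection{Infinite products}

Let $f(\gamma,m)$, for $\gamma\in L/K$ and $m\in Q(\gamma)+\Z$, be any integers such that $f(-\gamma,m)=f(\gamma,m)$ and $f(\gamma,m)=0$ for $m\ll0$. For $\lambda\neq0$ put $\mult(\lambda)=f(\lambda+K,Q(\lambda))$ and form the formal product
\[ P=\prod_{\lambda\in L^+}(1-e^\lambda)^{\mult(\lambda)}=\sum_\lambda b(\lambda)e^\lambda . \]
Exponents which depend on the norm and on any congruence class can be put in this form by making $K$ smaller and extending them by $0$. We say that $P$ has \emph{moderate growth} if $b$ is supported in a translate of $\bar C$ and is bounded by a polynomial in $\lambda$. We identify $e^\lambda$ with the function $e((\lambda,Z))$.

\begin{thm}\label{main}
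The product $P$ has moderate growth if and only if $e^\rho P$ is the Fourier expansion of a holomorphic automorphic form for some $\rho\in V$.

In this case the zeros of $P$ are rational quadratic divisors. Moreover there is a weakly holomorphic modular form of weight $1-n/2$ and type $\rho_K$ for some $\Gamma_0(N')$ whose coefficient at $q^{Q(\lambda)}e^{\lambda+K}$ is $\mult(\lambda)$ for all nonzero $\lambda\in L$.
\end{thm}

\begin{thm}\label{split}
Suppose that $K$ splits $II_{1,1}$. Then $P$ has moderate growth if and only if $\sum f(\gamma,m)q^me^\gamma$ is a weakly holomorphic modular form of weight $1-n/2$ and type $\rho_K$ for $SL_2(\Z)$ and $\sum_{j>0}f(j\gamma,j^2m)\geq0$ for all $m<0$.
\end{thm}

Both theorems fail in rank $2$, where the series $q$ on $II_{1,1}$ gives a product with a single factor. We do not treat the remaining lattices of ranks $3$ and $4$.

Holomorphic automorphic forms have moderate growth by the Koecher principle and the trivial estimate for their coefficients. With \eqref{borch} this gives the ``if'' parts. From now until the end of section 5 we assume that $P$ has moderate growth.

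\section{The zeros of the product}

\subsection{Quadrics}

The series $P$ converges on $\T$. Choose $y_0$ such that $\sum_{\lambda\neq0}|b(\lambda)|e^{-2\pi y_0(\lambda,Y_0)}<1$. Then
\[ \log P=-\sum_{\lambda\in L^+}\mult^*(\lambda)e^\lambda,\qquad \mult^*(\lambda)=\sum_{k|\lambda}\frac{\mult(\lambda/k)}k , \]
converges absolutely for $\Im Z=y_0Y_0$. By M\"obius inversion so does the product.

Write $P=P_0P_+$, where $P_+$ consists of the factors with $\lambda\in C$. In $P_0$ the norms and exponents are bounded. So $P_0$ is meromorphic on $\T$, with zeros and poles on hyperplanes $(\lambda,Z)\in\Z$ with $\lambda^2<0$. The product $P_+$ converges and has no zeros for $\Im Z\in y_0Y_0+C$. Each of the hyperplanes meets this region. Hence $P_+$ is holomorphic on $\T$. It is invariant under $K$ and $\Gamma_K$.

For an irreducible analytic hypersurface $\X\subset\T$ let $D(\X)\geq0$ be the order of $P_+$ along $\X$, and put
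\[ E(\X)=\sum_{k\geq1}\frac{\mu(k)}kD(k\X),\qquad\mbox{so that}\qquad D(\X)=\sum_{k\geq1}\frac1kE(k\X). \]
The region free of zeros shows that these sums are finite and that $E$ has locally finite support.

\begin{lem}\label{hecke}
Let $g$ be an isometry of $V$ preserving $C$, and let $L_g=\{\lambda\in L:g\lambda-\lambda\in K\}$. Then
\[ \sum_{r\in L_g'/K}E(\X+r)=\sum_{r\in(gL_g)'/K}E(g\X+r). \]
\end{lem}

\begin{proof}
Let $l$ be a multiple of the index $[L:L_g]=[L:gL_g]$. For large $\Im Z$ put
\[ G_l(Z)=-\sum_{d|l}\frac{\mu(d)}d\log P_+(dZ)=\sum_{(k,l)=1}\frac1k\sum_{\lambda\in L\cap C}\mult(\lambda)e((k\lambda,Z)). \]
Averaging over translations by $L_g'/K$ retains the terms with $\lambda\in L_g$. For these $\mult(g\lambda)=\mult(\lambda)$. Hence $\sum G_l(Z+r)=\sum G_l(gZ+r)$, with $r$ running over the two groups in the statement. The differentials of both sides are meromorphic on $\T$. Compare their residues along $\X$ and let $l$ become highly divisible.
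\end{proof}

\begin{prop}
Every component of $D$ is a quadric $(Z-r)^2=w$ with $r\in V_\R$ and $w\in\C\setminus[0,\infty)$.
\end{prop}

\begin{proof}
Let $\X$ be a component. Replace it by a real translate of $k\X$ which is a component, with $k$ as large as possible. Then $E(\X+r)=D(\X+r)\geq0$ for all real $r$, and $E(\X)>0$. By Lemma \ref{hecke}, for each rational $g$ in $SO_0(V_\R)$ some translate $g\X+r_g$ lies in the support of $E$.

Fix $Z_0\in\X$ and let $g$ range over a compact neighbourhood of $1$. Changing $r_g$ by $K$ we can keep $r_g$ bounded. Then $gZ_0+r_g$ stays in a compact subset of $\T$, so only finitely many hypersurfaces $g\X+r_g$ occur. The rational $g$ are dense. Hence the stabilizer $\mathcal A$ of $\X$ in $SO_0(V_\R)\ltimes V_\R$, which is closed, has an image in $SO_0(V_\R)$ with nonempty interior. So $\mathcal A$ maps onto $SO_0(V_\R)$.

The translations in $\mathcal A$ form a closed invariant subgroup of $V_\R$. It is not $V_\R$, so it is $0$. By Whitehead's lemma $\mathcal A$ fixes a point $r\in V_\R$. The complexified Lie algebra of $\mathcal A$ is tangent to $\X$ and spans the tangent spaces of the level sets of $(Z-r)^2$. So this function is constant on $\X$. Its level sets in $\T$ are smooth, and they are connected because $n\geq3$.
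\end{proof}

\subsection{The density of the zeros}

Put $\phi=\log|P|$. For $0<y\leq1/2$ the subharmonic function $\tau\mapsto\phi(X+\tau Y_0)$ is bounded above by $O(\log1/y)$ on $\Im\tau\geq y$. It is bounded below at a fixed large height. Poisson's inequality gives
\begin{equation}\label{line}
\int_0^1|\phi(X+(x+iy)Y_0)|\,dx=O(\log1/y)\qquad\mbox{uniformly in }X\in V_\R .
\end{equation}

Let $\phi_\lambda(y)$ be the coefficient of $e((\lambda,X))$ in $\phi(X+iyY_0)$. Put $\omega=(\lambda,Y_0)$, and let $\vol$ be the covolume of $K$. For $x\in Y_0^\perp$ write $|x|^2=-x^2$, and let $\tau_w(x)$ be the square root of $w+|x|^2$ in the upper half plane, when there is one. The quadric $(Z-r)^2=w$ meets $V_\R+i\R_{>0}Y_0$ in the points $r+x+\tau_w(x)Y_0$. The hyperplanes of $P_0$ do not meet this set. Applying the Laplacian in $\tau$ we get
\begin{equation}\label{ode}
\phi_\lambda''-(2\pi\omega)^2\phi_\lambda=\frac{2\pi}{\vol}\sum_{r,w}D(r,w)\int e\big(-(\lambda,r+x)-\omega\Re\tau_w(x)\big)\,\delta(y-\Im\tau_w(x))\,dx ,
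\end{equation}
where $r$ runs over $V_\R/K$. Since $\phi_0(y)=0$ for large $y$, we obtain from \eqref{line}
\[ \sum_{r,w}D(r,w)\int(\Im\tau_w(x)-y)_+\,dx=O(\log1/y). \]
If $w$ is not real, then $\Im\tau_w(x)\sim|\Im w|/2|x|$ as $x\to\infty$, and the integral is $\gg y^{2-n}$. This is impossible. So $w=-a^2$ with $0<a\leq y_0$.

From now on we label a quadric by its centre $r$ and its radius $a$. We write $D_a(r)=D(r,a)$ and $E_a(r)=E(r,a)$. These functions on $V_\R/K$ have finite support, and only finitely many radii exceed a given positive number. With the $\ell^1$-norm, the last estimate gives
\begin{equation}\label{dens}
\sum_{a\geq y}a^n\|D_a\|=O(\log1/y).
\end{equation}
The group $\Gamma_K$ permutes the support of $D_a$. Its subgroups of finite index fix no nonzero vector. Hence all centres are rational.

\subsection{The centres of the quadrics}

For a function $F$ on $V/K$ with finite support put $\hat F(\lambda)=\sum F(r)e(-(\lambda,r))$. This is a locally constant function on $L\otimes\hat\Z$. We call $F$ \emph{radial} if $\hat F$ factors through $\Omega_0$. Then we regard $\hat F$ as a locally constant function on $\Omega$ which vanishes outside $\Omega_0$.

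\begin{lem}
The functions $E_a$ are radial.
\end{lem}

\begin{proof}
Lemma \ref{hecke} gives $\hat E_a(g\lambda)=\hat E_a(\lambda)$ for $\lambda\in L_g$. Let $l$ be a multiple of $N$ and a period of $\hat E_a$. Let $\lambda,\lambda'\in L\otimes\hat\Z$ have the same image in $\Omega_0$. Replacing zero components by small isotropic vectors, we can assume that all components are nonzero. By Witt's theorem $\lambda'_p=g_p\lambda_p$ with $g_p\in SO(V_p)$. By weak approximation there is a rational $g\in SO_0(V_\R)$ close to $g_p$ for $p|l$. Choose $v\in L$ close to $\lambda$ at these primes and highly divisible at the other primes where $g$ is not integral. Then $v\in L_g$ and $\hat E_a(\lambda)=\hat E_a(v)=\hat E_a(gv)=\hat E_a(\lambda')$.
\end{proof}

Let $\E$ be the space of radial functions supported on $\Delta=K[1/N]/K$. These are the radial $F$ for which $\hat F$ is constant along $\Z_g$. For $F\in\E$, a good $c$ and $u\in(\Z/c)^\times$ define
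\[ F_{c,u}(v/c)=F(v)\psi_g(uQ(v)/c),\qquad v\in K[1/N], \]
and $F_{c,u}=0$ elsewhere. Completing the square gives
\begin{equation}\label{twist}
\hat F_{c,u}(\gamma,m)=\mathfrak g(u,c)\,\hat F(\gamma/c,m/c^2)\,\psi_g(-\bar um/c),
\end{equation}
where $u\bar u\equiv1\bmod c$ and $\mathfrak g(u,c)$ is a Gauss sum of absolute value $c^{n/2}$. Expanding in the characters of $\Z_g$ we see that every radial function is a finite sum of functions $F_{c,u}$.

The next result uses that $D$ is integral and nonnegative.

\begin{prop}\label{struct}
There are functions $F_{\alpha,t}\in\E$ with values in $N^{-1}\Z$, indexed by $0<\alpha\leq y_0$ and $t\in\Z_g$, such that
\[ E_a=\sum_{c\ \mathrm{good}}\frac1c\sum_t\sum_{u\in(\Z/c)^\times}\psi_g(tu/c)\,(F_{ca,t})_{c,u}\qquad\mbox{and}\qquad\sum_{\alpha,t}\alpha^n\|F_{\alpha,t}\|<\infty . \]
For each $\alpha$ only finitely many of them are nonzero. Moreover there are $\nu(\alpha)\geq0$ with $\sum\alpha^n\nu(\alpha)<\infty$ such that
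\begin{equation}\label{gauss}
|\hat D_a(\lambda)|\leq\sum_{k|\lambda}k^{n/2-1}\sum_{c\ \mathrm{good}}c^{n/2}\nu(ca)\qquad\mbox{for all nonzero }\lambda\in L .
\end{equation}
\end{prop}

\begin{proof}
In this proof $c,j,k$ are good. By the preceding remark
\[ E(r,a)=\sum_{c:\ cr\in K[1/N]}h_c^{ca}(Q(cr))(cr), \]
where $h^\alpha_c:\Z_g/c\to\E$ is a combination of the characters $\tau\mapsto\psi_g(u\tau/c)$ with $(u,c)=1$. For fixed $a$ almost all $h_c^{ca}$ vanish, and all of them do if $a>y_0$. Define
\[ H_0^\alpha(\tau+c\Z_g)=\sum_{k|c}\frac1k\,h^\alpha_{c/k}(\tau),\qquad H^\alpha(U)(\delta)=\sum_s\frac1s\,H_0^{s\alpha}(s^2U)(s\delta) \]
for $\delta\in\Delta$. The sums are finite. By orthogonality of characters $H_0^\alpha$ and $H^\alpha$ are finitely additive functions on the compact open subsets $U$ of $\Z_g$. From $D(r,a)=\sum_{l\geq1}E(lr,la)/l$ we get
\begin{equation}\label{DH}
D(r,a)=\sum_{c:\ cr\in K[1/N]}H^{ca}(Q(cr)+c\Z_g)(cr).
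\end{equation}
For fixed $a$, the function $H^{ca}$ vanishes on all classes modulo $c$ for almost all $c$, and for all $c$ if $a>y_0$.

Let $\delta\in\Delta$ and $\tau\in\Z_g/c$. Modulo $cK$ there are at least $\epsilon(c)c^{n-1}$ vectors $v\in\delta$ which are primitive modulo $c$ and satisfy $Q(v)\equiv\tau\bmod c$. Here $\epsilon(c)=\prod_{p|c}(1-1/p)$. This follows from the number of points on a quadric over $\mathbb F_p$ and Hensel's lemma. For each such $v$, formula \eqref{DH} gives
\begin{equation}\label{pos}
D(v/c,\alpha/c)=\sum_jH^{j\alpha}(j^2\tau+jc\Z_g)(j\delta)=:D^\alpha_c(\tau,\delta).
\end{equation}
So $D_c^\alpha$ takes values in the nonnegative integers. Descending induction on $c$, with $a=\alpha/c$ fixed, shows that $H^\alpha$ is integer valued.

For fixed $a$ take the largest $c$ such that $H^{ca}$ is nonzero on some class modulo $c$. On these classes it agrees with $D^{ca}_c\geq0$. So $H^{ca}(\Z_g)\neq0$, which forces $ca\leq y_0$. Hence $H^\alpha=0$ for $\alpha>y_0$.

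Let $\nu(\alpha)$ be the total variation of $H^\alpha$, summed over $\delta$, and put $\nu_0(\alpha)=\|H^\alpha(\Z_g)\|$. The map $\tau\mapsto j^2\tau$ from $\Z_g/c$ to $\Z_g/jc$ has fibres of size at most $j$. So the terms with $j>1$ in \eqref{pos} have $\ell^1$-norm at most $\nu_1(\alpha)=\sum_{j>1}j\nu(j\alpha)$. Since $D_c^\alpha\geq0$, we obtain for all $c$
\[ \nu(\alpha)\leq\nu_0(\alpha)+2\nu_1(\alpha),\qquad\nu_0(\alpha)\leq\|D_c^\alpha\|+\nu_1(\alpha). \]
The first inequality shows inductively that $\nu(\alpha)$ is finite, and that it is nonzero for only finitely many $\alpha\geq\alpha_0$, for any $\alpha_0>0$. Since $6|N$ we have $\sum_{j>1}j^{1-n}<1/10$. Multiplying by $\alpha^n$ and summing we find
\[ \sum_{\alpha\geq\alpha_0}\alpha^n\nu(\alpha)\leq2\sum_{\alpha\geq\alpha_0}\alpha^n\|D_c^\alpha\|\qquad\mbox{for all }c . \]
Multiply by $\epsilon(c)/c$ and sum over $c\leq R$. By \eqref{pos} and \eqref{dens} the right side becomes $O(\log R/\alpha_0)$, while $\sum_{c\leq R}\epsilon(c)/c\gg\log R$. Letting $R\to\infty$ gives $\sum\alpha^n\nu(\alpha)<\infty$.

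An integer valued finitely additive function of bounded variation is a finite sum of point masses. M\"obius inversion gives
\[ H_0^\alpha(U)(\delta)=\sum_{s|N}\frac{\mu(s)}sH^{s\alpha}(s^2U)(s\delta). \]
So $H_0^\alpha$ is a finite sum of masses $F_{\alpha,t}\in\E$ at points $-t$, and they have the stated properties. The formula for $E_a$ follows because $h_c^\alpha$ is the part of $\tau\mapsto H_0^\alpha(\tau+c\Z_g)$ belonging to the primitive characters.

Finally insert the point masses of $H^\alpha$ in \eqref{DH}, and detect the condition $Q(v)+t\equiv0\bmod c$ by characters $u\bmod c$. The Gauss sum for $u$ with $(u,c)=k$ vanishes unless $k|\lambda$, and then it has absolute value $(kc)^{n/2}$. This gives \eqref{gauss}.
\end{proof}

\subsection{An exact formula}

We need to know that the boundary values of $\phi$ are constant. This is the point where the rank is used most strongly.

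\begin{lem}\label{rigid}
Let $\phi$ be any function which is periodic under a lattice in $V$ and satisfies \eqref{line}. Let $\lambda_j$ be a parabola \eqref{parab} in the dual lattice. Suppose that $\phi_{\lambda_j}(J^{-3})\to\beta$ as $J\to\infty$, uniformly for $1\leq j\leq J$. Then $\beta=0$.
\end{lem}

\begin{proof}
Put $g(X)=\sum_{j=1}^Je(-(\lambda_j,X))$ and evaluate $\phi$ at height $J^{-3}$. The integral $\int|g|^6$ over the torus counts the pairs of triples in $[1,J]$ with equal sums and equal sums of squares. By the divisor bound it is $O(J^{3+\varepsilon})$ (cf.~\cite{Bo}). The derivative $g'$ in the direction $Y_0$ has coefficients $O(J^2)$, so $\int|g'|^6=O(J^{12})\int|g|^6$. Hence
\[ \int\max_{0\leq x\leq1}|g(X+xY_0)|^6\,dX\leq\int\big(|g|^6+6|g|^5|g'|\big)=O(J^{5+\varepsilon}). \]
By \eqref{line} we get $\int|\phi|\,|g|^6=O(J^{5+2\varepsilon})$ and $\int|\phi|=O(\log J)$. H\"older's inequality now gives $J(\beta+o(1))=\int\phi g=O(J^{5/6+\varepsilon})$.
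\end{proof}

Define
\[ \I(x)=\sum_{k\geq0}\frac{x^k}{k!\,\Gamma(\kappa+k)},\qquad\Rad(\gamma,m)=\sum_aa^n\hat E_a(\gamma,m)\,\I(2\pi^2a^2m). \]

\begin{prop}\label{exact}
For all nonzero $\lambda\in L$, whatever the sign of the norm,
\[ \mult(\lambda)=\frac{2\pi^\kappa}{\vol}\,\Rad(\lambda+K,Q(\lambda)). \]
\end{prop}

\begin{proof}
Put $W=2\pi|\omega|$ and $h_a(x)=\sqrt{a^2-|x|^2}$. Solving \eqref{ode} downwards from large $y$ gives
\[ \phi_\lambda(y)=-\tfrac12\mult^*(\lambda)e^{-Wy}+\frac{2\pi}{\vol}\sum_a\hat D_a(\lambda)\int_{|x|<a}e(-(\lambda,x))\frac{\sinh W(h_a(x)-y)_+}W\,dx . \]
We have
\[ \sinh W(h-y)_+=e^{-Wy}\sinh Wh-e^{-W\max(h,y)}\sinh W\min(h,y), \]
and the last term lies between $0$ and $W\min(h,y)$. The integral of $e(-(\lambda,x))\sinh(Wh_a(x))/W$ is half the integral of an exponential over the $n$-dimensional ball of radius $a$. It equals $\frac12\pi^{n/2}a^n\I(\pi^2a^2\lambda^2)$. Hence
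\[ \phi_\lambda(y)=e^{-Wy}\beta(\lambda)+O\Big(\sum_aa^{n-1}\min(a,y)|\hat D_a(\lambda)|\Big), \]
where
\[ \beta(\lambda)=-\tfrac12\mult^*(\lambda)+\frac{\pi^\kappa}{\vol}\sum_aa^n\hat D_a(\lambda)\I(\pi^2a^2\lambda^2). \]
By \eqref{gauss} the sums converge absolutely, and the error term tends to $0$ with $y$ uniformly on the orbit $\Gamma_K\lambda$. On this orbit $\beta$ is constant. On a parabola in it we have $W=O(j^2)$. So Lemma \ref{rigid} gives $\beta(\lambda)=0$. Now use $\hat D_a(\lambda)=\sum_{k|\lambda}k^{n-1}\hat E_{ka}(\lambda/k)$ and M\"obius inversion.
\end{proof}

\section{Modularity of the exponents}

\subsection{Gauss sums}

We write rational numbers in lowest terms as $x=u/c$ with $c=\den x>0$, and $M=\left(\begin{smallmatrix}u&b\\c&d\end{smallmatrix}\right)$ denotes a corresponding element of $SL_2(\Z)$.

Let $\xi:\Q\to\C[L/K]$ satisfy $\xi(x+1)_\beta=e(-Q(\beta))\xi(x)_\beta$ and vanish on almost all classes modulo $\Z$. It has period $N$. Define functions on $V/K$ and on $\Omega$ by
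\begin{align*}
[\xi](r)&=\sum_{x\in\Q/\Z:\ cr\in L}\frac1c\,\xi(x)_{cr}\,e(xQ(cr)),\\
\xi^*(\gamma,m)&=\sum_{x\in\Q/\Z}\frac1c\,e\Big(\frac{d(Q(\lambda)-m)}c\Big)\sum_{v\in L/cK}\xi(x)_v\,e\Big(\frac{uQ(v)-(\lambda,v)}c\Big),
\end{align*}
where $\lambda\in\gamma$ and $m\in Q(\gamma)+\Z$. By \eqref{shin}
\begin{equation}\label{star}
\xi^*(\gamma,m)=\vartheta\sum_{x\in\Q/\Z}c^{n/2-1}e(-dm/c)\big(\bar\rho_K(M)^{-1}\xi(x)\big)_\gamma .
\end{equation}
So $\xi^*$ does not depend on $\lambda$, and $\xi\mapsto\xi^*$ is a bijection onto the locally constant functions on $\Omega$. The Fourier transform of $[\xi]$ is $\xi^*(\lambda+K,Q(\lambda))$. Hence a radial function $F$ equals $[\xi_F]$ for the unique $\xi_F$ with $\xi_F^*=\hat F$ on all of $\Omega$.

If $F\in\E$, then $\xi_F$ is supported on $\Z[1/N]$. In this case we extend $\xi_F$ from $\Z[1/N]$ to $\Q_S$ by continuity, and from now on $\xi_F(x)$ denotes the value of this extension, also for $x\in\Q$.

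\begin{lem}\label{coef}
\begin{enumerate}
\item For $F\in\E$ the function $\xi_{F_{c,u}}$ equals $c\,\xi_F(x)$ at the $x$ with $\den x=sc$ and $s^2x\equiv u/c\bmod\Z_g$, and it vanishes elsewhere.
\item Let $F$ be radial with rational values, and $\xi=\xi_F$ as a function on $\Q$. If $\sigma\in\mathrm{Aut}(\C)$ acts on the roots of unity by $\hat k\in\hat\Z^\times$, then $\sigma\xi(x)=\xi(kx)$ for all integers $k$ sufficiently close to $\hat k$.
\item There is an integer $C_0$ such that for all $F\in\E$
\[ \sum_ss^{n-1}\max_{\den x=s}|\xi_F(x)|\leq C_0\|F\| , \]
and such that $C_0\xi_F(x)$ has algebraic integer entries if $NF$ is integer valued.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the term of $F=[\xi_F]$ belonging to $x_1=u_1/s$. The operation $F\mapsto F_{c,u}$ turns it into the stated term with denominator $sc$. For this $x$ we have $\psi_S(-dm/sc)=\psi_S(-d_1m/sc^2)$ and $\psi_g(-dm/sc)=\psi_g(-\bar um/c)$, up to a factor depending on $\gamma$. These are the frequencies in $m$ given by \eqref{twist}. A single frequency is determined by one value for each $\gamma$. So \eqref{twist} holds for each term on all of $\Omega$, and the claim follows by summing over $x_1$.

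(2) Put $\xi^\sigma(x)=\sigma\xi(x/\hat k)$. The definitions give $[\xi^\sigma]=\sigma[\xi]$ and $(\xi^\sigma)^*(\hat k\gamma,\hat k^2m)=\sigma\xi^*(\gamma,m)$. The set $\Omega_0$ is stable under this scaling. So $\xi^\sigma=\xi$.

(3) Fix $\gamma$. Since $Q$ is a submersion away from $0$, there is a locally constant rational function $\omega$ on $L_S$ with two properties. It vanishes on vectors with a zero component, and $\omega(\lambda)d\lambda$ maps to Haar measure on the $\gamma$-part of $\Omega_{0,S}$. By \eqref{star}
\[ \vartheta s^{n/2-1}\big(\bar\rho_K(M)^{-1}\xi_F(x)\big)_\gamma=\sum_{\delta\in\Delta}F(\delta)I(\delta),\qquad I(\delta)=\int\omega(\lambda)\psi_S\Big(\frac dsQ(\lambda)-(\lambda,\delta)\Big)d\lambda . \]
Write $\omega$ as a combination of indicator functions of cosets and work at one prime $p$. If $s_p$ is large, complete the square. The integral vanishes unless $s\delta/d$ lies in the coset, and then it is $s_p^{-n/2}$ times a root of unity and a fixed algebraic number. If $s_p$ is bounded, the integral vanishes unless $\delta_p$ is bounded, and it takes finitely many algebraic values.

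So $I(\delta)=0$ unless the order of $\delta$ agrees with $s$ up to bounded factors at each $p$. Moreover $s^{n/2}I(\delta)$ is bounded and has bounded denominator. This proves the inequality.

Both $F$ and $I$ are invariant under a fixed open subgroup of $O(K_S)$ which is a product of pro-$p$ groups. The orbit map at a primitive vector has rank $n-1$. So the orbit of $\delta_p$ has $p$-power size $\gg s_p^{n-1}$ if $I(\delta)\neq0$. Therefore $s^{1-n/2}\sum F(\delta)I(\delta)$ has bounded denominator. As $\rho_K$ has finite image, the same holds for $\xi_F(x)$.
\end{proof}

\subsection{Poincar\'e series}

A \emph{system} is a function $B:\Q\times\R_{>0}\to\C[L/K]$ with $B(x+1,A)_\beta=e(-Q(\beta)-A)B(x,A)_\beta$ and $\|B\|<\infty$. Here $\|B\|$ is the infimum of $\sum_kw_k/k$ over all $w_k\geq0$ such that
\[ w(c):=\sum_AA^{n/2}\max_{\den x=c}|B(x,A)|\leq\sum_{k|c}w_k\qquad\mbox{for all }c . \]
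We call $B$ \emph{periodic} if only finitely many $A$ occur and $B(u/c,A)$ depends only on $(c,u)$ modulo some $N'$. A system defines an absolutely convergent series of weight $\kappa$ and type $\bar\rho_K$,
\[ G_B(\tau)=\sum_M\sum_AA^{n/2}\big(B(u/c,A)e(A\tau)\big)\big|M , \]
where $M$ runs over the elements of $\langle T\rangle\backslash SL_2(\Z)$ with $c>0$.

Let $x_0=u_0/c_0$, with matrix $M_0$, and let $G_B^{x_0}$ be $G_B|M_0^{-1}$ with the term $M=M_0$ omitted. Fix a limit $\LIM$ along an ultrafilter as $R\to\infty$ and put
\[ \RR_B(x_0,A)=-A^{-n/2}\LIM\frac{c_0}R\int_0^{R/c_0}G_B^{x_0}(\tau)e(-A\tau)\,d\zeta,\qquad\tau=-\zeta+i/A . \]
The terms of $G^{x_0}_B$ are indexed by the bottom rows $(c',d')$ of $M'=MM_0^{-1}$. These are the coprime pairs with $c'\neq0$ and $c=c'u_0+d'c_0>0$. If $u'$ is the upper left entry of $M'$, then
\begin{equation}\label{rel}
\frac{d'}{c'}=\frac c{c'c_0}-x_0,\qquad\frac uc=\frac{u'}{c'}-\frac{c_0}{c'c}.
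\end{equation}

\begin{lem}\label{mean}
We have $|\RR_B(x_0,A)|=O(\|B\|)$, and the terms with $|c'|>c^*$ contribute $O(\|B\|\,{c^*}^{2-\kappa})$. The constants do not depend on $B$, $x_0$ or $A$. If $B$ is periodic modulo $N'$, then $\RR_B(x_0,A)$ depends only on $(c_0,u_0)$ modulo $N'$ and on $A$.
\end{lem}

\begin{proof}
The term $(c',d')$ is at most $w(c)|c'|^{-\kappa}|\tau+d'/c'|^{-\kappa}$. The integral of the last factor over the horizontal line is $O(A^{n/2})$. So it suffices to bound the upper density on $\R$ of the measure with masses $w(c)|c'|^{-\kappa}$ at the points $c/c'c_0$.

Fix $k$ and $c'$, and put $g=(k,c_0)$. The points with $k|c$ and $c\equiv c'u_0\bmod c_0$ exist only if $g|c'$, and then they have density $|c'|g/k$. The number of them in $[-R,R]$ is always at most $|c'|c_0R/k$, so dominated convergence applies. The upper density is therefore at most a constant times
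\[ \sum_k\frac{w_k}k\sum_{g|c'}g|c'|^{1-\kappa}. \]
Since $\kappa>2$ the inner sum is $O(1)$, and its part with $|c'|>c^*$ is $O({c^*}^{2-\kappa})$.

A periodic $B$ extends to all primitive pairs modulo $N'$. Then $G_B^{x_0}$ differs from the corresponding sum over all $M'$ with $c'>0$ by terms with $d'/c'\leq-x_0$. Their sum tends to $0$ as $\zeta\to\infty$. The complete sum is periodic in $\tau$ and depends only on $(c_0,u_0)$ modulo $N'$.
\end{proof}

The zeros of $P$ define the function
\[ B(x,A)=\xi_{E_a}(x)e(-Ax),\qquad a=\sqrt{2A}/\den x . \]
By Proposition \ref{struct} and Lemma \ref{coef}(1) it is a sum of \emph{pieces} $B_i$ indexed by $i=(\alpha,t,s)$. The piece $B_i$ is supported on $A=A_i=s^2\alpha^2/2$, and there
\begin{equation}\label{piece}
B_i(x,A_i)=\xi_i(x)\chi_i(x),\qquad\chi_i(x)=\psi_g(t_ix)e(-A_ix),\qquad t_i=s^2t .
\end{equation}
Here $\xi_i(x)=\xi_{F_{\alpha,t}}(x)$ if $(\den x)_S=s$, and $\xi_i(x)=0$ otherwise. Note that $\chi_i$ is a character of $\Q$, and that $\xi_i$ is a function on $\Q_S$ with compact support and period $N\Z_S$. For given $A$ and $s$ there are finitely many pieces, and they have distinct $t_i$. We have $\|B_i\|\leq\alpha^ns^{n-1}\max|\xi_i|$. So Lemma \ref{coef}(3) gives $\sum\|B_i\|<\infty$, and $B$ is a system.

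\begin{prop}\label{self}
The series $G_B$ is a polynomial in $q^{1/N}$, and $B=\RR_B$.
\end{prop}

\begin{proof}
Expand each term of $G_B$ by the Lipschitz formula. For $m>0$ the coefficient of $q^me^\gamma$ is
\[ (-2\pi i)^\kappa m^{n/2}\sum_{x\in\Q/\Z}\sum_AA^{n/2}c^{-\kappa}e\Big(\frac{Au+md}c\Big)\big(\bar\rho_K(M)^{-1}B(x,A)\big)_\gamma\,\I\Big(-\frac{4\pi^2Am}{c^2}\Big). \]
By \eqref{star} this is a constant times $m^{n/2}\Rad(\gamma,-m)$. It vanishes if $(\gamma,-m)\notin\Omega_0$. Otherwise $(\gamma,-m)$ comes from a vector of $L$, and the coefficient vanishes for large $m$ by Proposition \ref{exact}.

So $G_B$ is bounded, and $G_B|M_0^{-1}$ tends to $0$ along horizontal lines. The omitted term is $\sum_AA^{n/2}B(x_0,A)e(A\tau)$. Taking means gives $B=\RR_B$.
\end{proof}

\subsection{Rationality}

So far the real number $A_i$ and the profinite integer $t_i$ are unrelated. For a rational quadratic divisor they would be equal.

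\begin{prop}\label{sieve}
Let $B_{i_0}\neq0$ be a piece, $A=A_{i_0}$ and $t=t_{i_0}$. Then $A$ is rational, and $t\equiv A\bmod\ell$ for all but $O(\sqrt\Lambda)$ of the good primes $\ell\leq\Lambda$.
\end{prop}

\begin{proof}
If $A$ is irrational let $\mathcal Q$ be the set of all good primes. Otherwise let it be the set of good primes $\ell\nmid\den A$ with $t\not\equiv A\bmod\ell$. Both claims follow if $\mathcal Q$ has $O(\sqrt\Lambda)$ elements up to $\Lambda$. We may discard finitely many primes and split $\mathcal Q$ into finitely many parts. Choose integers $t_\ell\equiv t\bmod\ell$.

\emph{Isolating the piece.} Choose $x$ with $\xi_{i_0}(x)\neq0$. Consider the pieces with the same $A$ and $s$ as $B_{i_0}$. On the group of rational numbers in $N\Z_S$ their characters $\chi_i$ are distinct. So there are finitely many $z_k$ in this group and $a_k\in\C$ such that $\sum a_k\chi_i(z_k)$ is $1$ for $i=i_0$ and $0$ for the other $i$. Then
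\[ \sum_ka_kB(x+z_k+jN/\ell,A)=B_{i_0}(x,A)\,e(jN(t_\ell-A)/\ell). \]
Use $B=\RR_B$ and split $\mathcal Q$. We find a fixed $x_1=u_1/c_1$ such that
\begin{equation}\label{corr}
\Big|\frac1{\ell-1}\sum_{j=1}^{\ell-1}\RR_B(x_1+jN/\ell,A)\,e(jN(A-t_\ell)/\ell)\Big|\gg1\qquad\mbox{for }\ell\in\mathcal Q .
\end{equation}
By Lemma \ref{mean} this remains true if we keep only finitely many pieces of $B$ and finitely many $c'$. The terms with $c'<0$ contribute nothing to the mean. After splitting $\mathcal Q$ again we can keep a single piece $B_i$ and a single $c'>0$.

\emph{Computing the mean.} Let $g(c)$ be the indicator function of $c_S=s$, where $s$ belongs to this piece. Where $g(\den x)=1$, the function $B_i(x,A_i)$ is a finite combination of characters $\chi$ of $\Q$. Take $0\leq u'<c'$. By \eqref{rel}
\[ \chi(u/c)=\chi(u'/c')\,e(c_0\theta(c)),\qquad\mbox{where }e(\theta(c))=\chi(-1/c'c). \]
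Integrate the term $(c',d')$ against $e(-A\tau)$ over the whole horizontal line. The result is $g(c)e(c_0\theta(c))e(Ad'/c')$ times a function of $d'$ which has period $c'N$ and does not depend on $x_0$. Expand this function in a Fourier series. The contribution to $\RR_B(x_0,A)$ becomes a finite combination, with coefficients independent of $x_0$, of the numbers
\[ \LIM\frac{c_0}R\sum_{\substack{0<c\leq c'R\\c\equiv c'u_0\,(c_0)}}g(c)\,e(c_0\theta(c))\,e\Big(\big(A+\tfrac hN\big)\big(\tfrac c{c'c_0}-x_0\big)\Big),\qquad h\in\Z . \]

Now put $x_0=x_1+jN/\ell$, so that $c_0=c_1\ell$ and $u_0=u_1\ell+jNc_1$, and insert this in \eqref{corr}. The phase depends on $j$ through $e(-j(Nt_\ell+h)/\ell)$, and $j$ is determined by $c\equiv jc'Nc_1\bmod\ell$. So this factor is $e(-ck/\ell)$, where $kc'Nc_1\equiv Nt_\ell+h\bmod\ell$. We have
\[ \frac{A+h/N}{c'c_1\ell}-\frac k\ell\in\eta_\ell+\frac1{c'Nc_1}\Z,\qquad\eta_\ell=\frac{A-t_\ell}{c'c_1\ell}. \]
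The $c$ divisible by $\ell$ are missing, which causes an error $O(1/\ell)$. Expand the remaining congruence modulo $c_1$ in characters and split $\mathcal Q$ once more. We obtain a bounded function $g_1$ and a real function $\theta_1$, both independent of $\ell$, with
\[ \Big|\LIM\frac1R\sum_{c\leq c'R}g_1(c)\,e(\ell\theta_1(c)+c\eta_\ell)\Big|\gg1\qquad\mbox{for }\ell\in\mathcal Q . \]

\emph{The sieve.} Let $n_\Lambda$ be the number of $\ell\leq\Lambda$ in $\mathcal Q$. Sum the last inequality over these $\ell$ with suitable factors $z_\ell$ of absolute value $1$. A trigonometric polynomial $p$ of degree $\Lambda$ satisfies $\max|p|^4\ll\Lambda\int_0^1|p|^4$. With H\"older's inequality we get
\[ n_\Lambda^4\ll\Lambda\lim_{R\to\infty}\frac1R\sum_{c\leq R}\int_0^1\Big|\sum_\ell z_\ell\,e(\ell\theta+c\eta_\ell)\Big|^4d\theta . \]
The limit is at most the number of solutions of $\eta_{\ell_1}+\eta_{\ell_2}-\eta_{\ell_3}-\eta_{\ell_4}\in\Z$. This relation implies $\sum\pm(A-t_{\ell_k})/\ell_k\in\Z$. If $A$ is irrational, then $\sum\pm1/\ell_k=0$. If $A$ is rational, then each $A-t_{\ell_k}$ is an $\ell_k$-adic unit. In both cases $\{\ell_1,\ell_2\}=\{\ell_3,\ell_4\}$. Hence $n_\Lambda^4\ll\Lambda n_\Lambda^2$.
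\end{proof}

\subsection{Modular forms}

\begin{prop}\label{level}
The system $B$ is periodic. For some multiple $N'$ of $N$, the vector $B(u/c,A)$ depends only on $A$ and on the point $(c:u)\in\mathbb P^1(\Z/N')$.
\end{prop}

\begin{proof}
By Proposition \ref{sieve} all $A_i$ are rational, so
\[ B_i(x,A_i)=\xi_i(x)\psi_S(-A_ix)\prod_{p\nmid N}\psi_p((t_i-A_i)x). \]
Let $J>\den A_i$. Omit the factors with $p>J$, and replace the value by $0$ if $p^J|c$ for a good $p\leq J$. This gives a periodic system. It agrees with $B_i$ unless $c$ is divisible by such a $p^J$, by some $p^2$ with $p>J$, or by one of the exceptional primes $\ell>J$ of Proposition \ref{sieve}. The sum of the reciprocals of these numbers tends to $0$ as $J\to\infty$.

Hence $B$ is a limit of periodic systems in the norm $\|\cdot\|$. By Lemma \ref{mean} and $B=\RR_B$, there is a multiple $N'$ of $N$ such that for all $A$
\[ |B(u/c,A)-B(\tilde u/\tilde c,A)|<1/C_0\qquad\mbox{whenever }(c,u)\equiv(\tilde c,\tilde u)\bmod N' . \]
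By \eqref{piece} and Lemma \ref{coef}(3), the entries of $C_0B$ are algebraic integers. By Lemma \ref{coef}(2), the conjugates of the above difference are differences of the same kind, with $u,\tilde u$ replaced by $ku,k\tilde u$. So the difference is $0$.

The rule for $B(x+1,A)$ now shows that $NN'A\in\Z$ whenever $B(\cdot,A)\neq0$. For such an $A$, some conjugate of some entry has absolute value at least $1/C_0$. So $|B(u/c,A)|\geq1/C_0$ for some $u/c$ with $c\leq N'$. Hence $A^{n/2}\leq C_0\max_{c\leq N'}w(c)$, and only finitely many $A$ occur.

Finally let $\ell$ be a large prime and $\tilde x=x+NN'/\ell$. Then $(\tilde c,\tilde u)\equiv\ell(c,u)\bmod N'$. For the relevant pieces $\chi_i(NN'/\ell)$ is an $\ell$-th root of unity. So by \eqref{piece}, $C_0B(\tilde x,A)$ and $C_0B(x,A)$ are congruent modulo $1-e(1/\ell)$. As $B$ takes only finitely many values, they are equal. By Dirichlet's theorem $\ell$ can be any unit modulo $N'$.
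\end{proof}

So $B(x,A)$ is also defined for $x=\infty$. Since $P_+$ has real coefficients we have $E(-r,a)=E(r,a)$, and hence $B(x,A)_\beta=B(x,A)_{-\beta}$.

\begin{prop}\label{modular}
Let $N'$ be any integer such that $B$ factors through $\mathbb P^1(\Z/N')$. Then there is a weakly holomorphic modular form $f^*$ of weight $1-n/2$ and type $\rho_K$ for $\Gamma_0(N')$ whose coefficient at $q^{Q(\lambda)}e^{\lambda+K}$ is $\mult(\lambda)$ for all nonzero $\lambda\in L$.
\end{prop}

\begin{proof}
The function $G=G_B+\sum_AA^{n/2}B(\infty,A)q^A$ is a complete Poincar\'e series. It is a cusp form of weight $\kappa$ and type $\bar\rho_K$ for $\Gamma_0(N')$. By Proposition \ref{self} it is a polynomial in $q^{1/N}$, so $G=0$.

We look for $f^*$ with principal parts
\[ f^*|M^{-1}=\sum_A\overline{B(M\infty,A)}\,q^{-A}+O(1),\qquad M\in SL_2(\Z). \]
By Serre duality (\cite{B4}, Theorem 3.1) such a form exists if and only if the principal parts pair to $0$ with every cusp form of weight $\kappa$ and type $\bar\rho_K$. By unfolding, this pairing is a constant times the Petersson product with $G$. So $f^*$ exists.

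The weight of $f^*$ is negative. So the circle method \cite{RZ,R} expresses its coefficient at $q^me^\gamma$ as the sum of the integrals of the principal parts, against $e(-m\tau)$, over all Ford circles. This holds for either sign of $m$ and for $m=0$. In the variable $w=-1/c(c\tau+d)$ the integrals are
\[ \int_{\Im w=1}w^{-\kappa}e\Big(-Aw+\frac m{c^2w}\Big)dw=(-2\pi i)^\kappa A^{n/2}\,\I\Big(\frac{4\pi^2Am}{c^2}\Big). \]
So the coefficient is a nonzero constant times
\[ \sum_{x\in\Q/\Z}\sum_AA^{n/2}c^{-\kappa}e\Big(\frac{md-Au}c\Big)\big(\rho_K(M)^{-1}\overline{B(x,A)}\big)_\gamma\,\I\Big(\frac{4\pi^2Am}{c^2}\Big). \]
By \eqref{star} this is a nonzero constant times $\overline{\Rad(\gamma,m)}$. The exponents are real, so by Proposition \ref{exact} a multiple of $f^*$ has the required coefficients.
\end{proof}

\section{Automorphic forms}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to show that $P$ is automorphic. Take $N'$ and $f^*$ as above.

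\emph{A theta lift.} The Weil representation of $II_{1,1}(N')$ is the permutation representation on $(\Z/N')^2$, by a partial Fourier transform. Under this transform the vectors $e^{jz/N'}$ span the functions supported on the points $(0,k)$. The indicator function of the primitive points $(0,k)$ is
\[ v=\sum_jr(j)e^{jz/N'},\qquad r(j)=\frac1{N'}\sum_{k\in(\Z/N')^\times}e(-jk/N'). \]
It is fixed by $\Gamma_0(N')$, and its other translates vanish at all points $(0,k)$. So
\[ F=\sum_{M\in\Gamma_0(N')\backslash SL_2(\Z)}(f^*\otimes v)|M \]
is a modular form for $K\oplus II_{1,1}(N')$ with $c_{\lambda+jz/N'}(Q(\lambda))=r(j)\mult(\lambda)$ for $\lambda\neq0$. These numbers are rational. The space of such forms is spanned by forms with integral coefficients \cite{Mc}. So we can change $F$, keeping these coefficients, so that a multiple $lF$ has integral coefficients. We have
\[ \sum_jr(j)\log(1-e(j/N')x)=\sum_{d|N'}\frac{\mu(d)}d\log(1-x^d). \]
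Hence \eqref{borch} shows that $\Theta=e((\rho_1,Z))\prod_{d|N'}P(dZ)^{l\mu(d)/d}$ is a meromorphic automorphic form. We denote its weight by $lk_1$.

\emph{The divisor.} Let $\D$ be the divisor of $P$ and $\D_1=\mathrm{div}(\Theta)/l$. Let $s$ now run over the integers composed of primes dividing $N'$, and let $s^*$ be the pullback under $Z\mapsto sZ$. For each $\X$ the numbers $\D(s\X)$ are bounded. So M\"obius inversion gives
\[ \D=\sum_s\frac1s\,s^*\D_1 . \]
The multiplicities of $\D_1$ are bounded and $\sum1/s<\infty$. Hence some partial sum differs from $\D$ by less than $1/2$ along every hypersurface. The maps $Z\mapsto sZ$ lie in the rational orthogonal group, so this partial sum is invariant under an arithmetic group $\Gamma$. Since $\D$ is integral, it is invariant under $\Gamma$ as well. It consists of rational quadratic divisors.

\emph{A form with divisor $\D$.} The invariant function $U_1=l^{-1}\log|\Theta|+\frac{k_1}2\log(\Im Z)^2$ is integrable on its arithmetic quotient \cite{BK,Ku}. It satisfies $dd^cU_1=\D_1-k_1\varpi$, where $\varpi=-\frac12dd^c\log(\Im Z)^2$ is the invariant K\"ahler form.

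Denote by $\natural$ the average over $\Gamma$. For objects invariant under an arithmetic group it is a finite average. The functions $(s^*U_1)^\natural$ are bounded in $L^1(\Gamma\backslash\T)$, and the divisors $(s^*\D_1)^\natural$ have bounded total volume in $\Gamma\backslash\T$. So $U=\sum s^{-1}(s^*U_1)^\natural$ converges in $L^1(\Gamma\backslash\T)$, and
\[ dd^cU=\D^\natural-k\varpi=\D-k\varpi,\qquad k=k_1\sum_s1/s\in\Q . \]
As $\T$ is simply connected, $U=\log|\Psi|+\frac k2\log(\Im Z)^2$ for a holomorphic function $\Psi$ with divisor $\D$. The invariance of $U$ means that $\Psi$ has weight $k$ and a unitary multiplier for $\Gamma$. The abelianization of $\Gamma$ is finite by Kazhdan's theorem. So some power $\Psi^j$ has integral weight and trivial character.

\emph{Comparison.} We can write $\Psi^j=P^j\,e((j\rho,Z))\exp h(Z)$, where $\rho\in V$ and $h=\sum h(\lambda)e^\lambda$ is holomorphic and periodic under a lattice. The elements of $\Gamma_K$ change $P$ only by monomials. So the $h(\lambda)$ with $\lambda\neq0$ are invariant under a subgroup of finite index. By the Koecher argument they vanish outside $\bar C$.

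Therefore $P^j\exp h$ tends to a nonzero constant as $y\to\infty$ on $\Im Z=yY_0$, and it grows polynomially as $y\to0$. So \eqref{line} holds for its logarithm, and hence for $\Re h$. For nonzero $\lambda\in\bar C$ the Fourier coefficient of $\Re h$ is $\frac12h(\lambda)e^{-2\pi y(\lambda,Y_0)}$. Lemma \ref{rigid} gives $h(\lambda)=0$. So $\Psi$ is a constant multiple of $e^\rho P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
For $\tau\in Q(\beta)+\Z$ put
\[ J_c(A,\beta,\tau)=\frac1c\sum_{x\in c^{-1}\Z/\Z}B(x,A)_\beta\,e(x(\tau+A)). \]
From $E_a=[\xi_{E_a}]$ we get $D(r,a)=\sum_{c:\,cr\in L}J_c(a^2c^2/2,cr,Q(cr))$. Since $K$ splits $II_{1,1}$, there is a primitive $v\in L$ in the class $\beta$ with $Q(v)=\tau$. Then
\[ D(v/c,\sqrt{2A}/c)=\sum_{j\geq1}J_{jc}(j^2A,j\beta,j^2\tau). \]
Only finitely many $A$ occur, so by descending induction all values of $J_c$ are integers.

Define $J'_c$ in the same way from $B(x,A)-B(\infty,A)$. Note that $B(\infty,A)_\beta=0$ unless $Q(\beta)+A\in\Z$. So $J_c-J'_c$ equals $B(\infty,A)_\beta$ if $\tau+A\in c\Z$, and it is $0$ otherwise. We have $B(x,A)=B(\infty,A)$ when $N'|\den x$. Hence $J'_c\to0$ uniformly as $c$ runs through the factorials. It follows that $B(\infty,A)$ is integral and that $J'_c=0$ for large factorials $c$.

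So $B(x,A)$ does not depend on $x$, and Proposition \ref{modular} applies with $N'=1$. Every pair $(\gamma,m)$ comes from a nonzero vector of $L$, so $f^*=\sum f(\gamma,m)q^me^\gamma$. The inequalities say that the product \eqref{borch} has no poles.
\end{proof}

\section{Generalized Kac-Moody algebras}

Let $\mathfrak g$ be a generalized Kac-Moody algebra or superalgebra graded by $L$, with positive roots in $L^+$ and with root norms bounded below. We count odd roots with negative multiplicity. The denominator identity has the form \cite{B1,GN}
\[ e^\rho\prod_{\alpha\in L^+}(1-e^\alpha)^{\mult(\alpha)}=\sum_{w\in W}\pm\,w\Big(e^\rho\sum_\mu\varepsilon(\mu)e^\mu\Big). \]
If there are no real roots we take $\rho=0$. The $\mu$ lie in $\bar C$ and in the closed Weyl chamber. For $\mu^2>0$ the number $-\varepsilon(\mu)$ is the multiplicity of $\mu$ as a simple root. For a primitive $\mu$ of norm $0$ we have $\sum_k\varepsilon(k\mu)q^k=\prod_k(1-q^k)^{m_k}$, where $m_k$ is the multiplicity of $k\mu$ as a simple root.

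\begin{thm}\label{gkm}
Suppose that $\mult(\alpha)$ depends only on $\alpha^2$ and $\alpha+K$. Then the denominator function of $\mathfrak g$ is a holomorphic automorphic form if and only if $\rho\in\bar C$ and $\varepsilon(\mu)$ grows at most polynomially. In this case the root multiplicities are the coefficients of a weakly holomorphic modular form of weight $1-n/2$.
\end{thm}

\begin{proof}
The vectors $w(\rho+\mu)$ are distinct, and $(w(\rho+\mu),Y_0)\geq(\rho+\mu,Y_0)$. So the conditions are necessary, and they imply that the product $P$ has moderate growth. By Theorem \ref{main} some $e^{\rho'}P$ is automorphic. We show that $\rho'=\rho$.

Up to constant factors $e^{\rho'}P$ is invariant under a subgroup of finite index in $\Gamma_K$. If there are no real roots, then $P$ itself is invariant, and so $\rho'=0$. Otherwise the real roots span $V$. The reflection $w$ in a real root multiplies $e^{\rho'}P$ by $\pm e^{w(\rho'-\rho)-(\rho'-\rho)}$. This exponent is fixed by a subgroup of finite index, so it is $0$. Hence $\rho'-\rho$ is orthogonal to all real roots.
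\end{proof}

For the twisted fake monster algebras and superalgebras in \cite{S1} the numbers $\varepsilon(\mu)$ are coefficients of holomorphic eta products. So their automorphy follows from the denominator identities alone, without constructing a vector valued modular form. In the other direction we can now characterize algebras by properties in which modular forms do not appear.

\begin{cor}
Let $\mathfrak g$ be a generalized Kac-Moody Lie algebra with root lattice $II_{1,n-1}$, $n>2$. Suppose that the root multiplicities depend only on the norm, that $\rho\in\bar C$, and that $\varepsilon(\mu)$ grows at most polynomially. Then $n$ is $10$, $18$ or $26$, and $\mult(\alpha)$ is the coefficient of $q^{\alpha^2/2}$ in $E_4^{(26-n)/8}/\eta^{24}$. For $n=26$ these are the multiplicities of the fake monster algebra.
\end{cor}

\begin{proof}
Real roots have multiplicity $1$, and their reflections preserve the root lattice. Every negative even number is the norm of a primitive vector. So all real roots have norm $-2$. By Theorem \ref{split} the generating function $f$ of the multiplicities is a nonzero modular form of negative weight $1-n/2$ for $SL_2(\Z)$. Hence $f=q^{-1}+O(1)$. Then $f\eta^{24}$ is a holomorphic modular form of weight $13-n/2$ with constant term $1$, and $n\equiv2\bmod8$.
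\end{proof}

\end{document}
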